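\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cm}{\mathrm{cm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\NS}{\mathrm{NS}}
\DeclareMathOperator{\Gal}{Gal}
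\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Abelian motives and quotients of products of complex two-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, outside the middle degree, the motive of a compact congruence quotient of a product of complex two-balls comes from abelian varieties with complex multiplication. Here motives are taken in the sense of Andr\'e. In particular, all Hodge classes in these degrees are absolute Hodge. We prove the same for the rank one pieces of the middle cohomology of compact Picard modular surfaces. As an application, the Cartwright--Steger surface has an abelian motive, and all its powers satisfy the Hodge and Tate conjectures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a piece of the cohomology of a Shimura variety has the $L$-function of an algebraic Hecke character. Does it come from an abelian variety with complex multiplication? The Tate conjecture predicts that it does. In degree one the Albanese map supplies the required correspondence. In higher degree there is usually no abelian variety in sight, and rigidity rules out the deformation arguments that work for K3 surfaces. We answer the question in Andr\'e's category of motives \cite{andre} for quotients of products of complex two-balls, in every degree but the middle one.

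\subsection{The main theorems}

Let $F$ be a totally real field and $E/F$ a CM extension. Let $G$ be the special unitary group either of a three-dimensional hermitian space $V$ over $E$, or of a central division algebra of degree three over $E$ with a unitary involution. We say that $G$ is of the \emph{first} or the \emph{second kind} accordingly. We assume that $G$ is anisotropic and is isomorphic to $\SU(2,1)$ at exactly $d\ge 1$ real places. Let $\B$ be the unit ball in $\C^2$. Let $\Gamma\subset\PU(2,1)^d$ be a torsion-free lattice containing the image of a congruence subgroup of $G(F)$. Then
\[
X=\Gamma\backslash\B^d
\]
is a smooth projective variety of dimension $2d$.

By a \emph{CM motive} we mean an object of the Tannakian category of Andr\'e motives generated by complex abelian varieties with complex multiplication. This asks for more than a CM Hodge structure: the comparison with an abelian variety has to be a motivated cycle.

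\begin{mthm}\label{thm:main}
For every $i\neq 2d$, the motive $h^i(X)$ is a CM motive. Consequently, in these degrees:
\begin{enumerate}
\item every Hodge class on $X$ is motivated, and hence absolute Hodge;
\item the Mumford--Tate conjecture holds for $H^i(X)$. In particular, the $\ell$-adic Tate classes are spanned by the Hodge classes.
\end{enumerate}
\end{mthm}

Part (1) is Deligne's conjecture on absolute Hodge classes \cite{deligne} for these cohomology groups. When $d\ge2$ the Albanese variety of $X$ is trivial. Already for $d=3$, the group $H^4(X)$ can contain Hodge classes that are accounted for neither by divisors nor by special cycles (Remark \ref{rem:example}).

The proof covers the non-tempered part of the middle cohomology as well. For surfaces we can say more. Suppose that $d=1$ and that $G$ is of the first kind, and let $S_K$ be the Picard modular surface of level $K\subset\U(V)(\A_f)$. An irreducible representation $\pi_f$ of $\U(V)(\A_f)$ occurs in $\varinjlim_K H^2(S_K,\C)$ with a multiplicity $m(\pi_f)\le 3$. Let $h^2(S_K)_1$ be the summand of $h^2(S_K)$ cut out by the $\pi_f$ with $m(\pi_f)=1$.

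\begin{mthm}\label{thm:surface}
The motive $h^2(S_K)_1$ is a CM motive.
\end{mthm}

We apply this to the Cartwright--Steger surface \cite{cs,cky}, a ball quotient with $p_g=q=1$ and Euler number three. Since this surface is rigid, it lies outside the scope of Moonen's results \cite{moonen} on families with $h^{2,0}=1$.

\begin{mthm}\label{thm:cs}
Let $Z$ be the Cartwright--Steger surface.
\begin{enumerate}
\item The motive of $Z$ is a CM motive. The transcendental part of $h^2(Z)$ is isomorphic to that of $h^2(A\times A)$, where $A=\C/\Z[\sqrt{-1}]$.
\item The periods of a holomorphic two-form on $Z$ defined over $\Qbar$ lie in $\Qbar\cdot\Gamma(1/4)^4/\pi$.
\item The Hodge conjecture, and the Tate conjecture over number fields, hold for every power of $Z$.
\end{enumerate}
\end{mthm}

\subsection{Outline of the proof}

We do not relate $X$ to an abelian variety directly. We construct a larger unitary Shimura variety $X^\sharp$ and maps
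\[
X\longrightarrow X^\sharp\longleftarrow Y_1\times\cdots\times Y_q,
\]
where the $Y_j$ are Picard modular surfaces, and we compare the two restrictions of a class on $X^\sharp$.

\subsubsection{Arthur packets}
By Rogawski's classification, the cohomology of $X$ outside the middle degree is generated by Chern classes and by theta lifts from $\U(1)$. In each of the $d$ variables, such a lift is a holomorphic or antiholomorphic form of degree one or two.

\subsubsection{Changing the signature}
Enlarging $V$ by a positive definite space replaces each $\B$ by a larger ball. Our method does not extend forms of degree two in this way. We therefore first rescale the hermitian form so that its signature becomes $(1,2)$ at the places where the degree is two. After enlargement, the local groups are $\SU(N-1,1)$ and $\SU(N-2,2)$. The theta series extends to the resulting variety $X^\sharp$, and its degree at each place equals the real rank.

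\subsubsection{Restriction to products}
For $N$ large, $X^\sharp$ receives products of $q$ Picard modular surfaces, where $q$ is the total real rank. We show that the forms in question are detected by their components in $H^1(Y_1)\otimes\cdots\otimes H^1(Y_q)$. The Albanese varieties of the $Y_j$ have complex multiplication, and the theorem follows.

\begin{rem}
The case $d=i=1$ of Theorem \ref{thm:main} is due to Murty and Ramakrishnan \cite{mr} and is an input to our proof; see also Liu \cite{liu}. Blasius and Rogawski proved the Tate conjecture for Picard modular surfaces \cite{br92} and studied the cohomology of congruence subgroups of $\SU(2,1)^d$ \cite{br00}. Bergeron, Millson and M{\oe}glin \cite{bmm} proved the Hodge and Tate conjectures for compact standard quotients of a single ball, away from the middle third of the degrees, using special cycles and divisors.

The recent proof of the Hodge conjecture for CM abelian varieties \cite{openai} uses products of theta one-forms on Picard modular surfaces. It applies to all classes pulled back from the Albanese variety of such a surface, but it gives no correspondence for the classes considered here when $d\ge2$. Our theorems do not depend on it.
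\end{rem}

\begin{rem}
Several of our tools are standard. Holomorphic forms of the kind used in \S\ref{sec:theta} were constructed by Anderson \cite{anderson}; see also \cite[Ch.~VIII]{bw}. The use of real approximation to detect holomorphic forms on subvarieties goes back to Oda \cite{oda} and to Clozel and Venkataramana \cite{cv}. Ichino and Prasanna \cite{ip} obtained Hodge classes on products of quaternionic Shimura varieties by restricting theta classes of low degree from a larger unitary Shimura variety.

The relation between endoscopy and theta lifting for $\U(3)$ is due, in the quasi-split case, to Gelbart, Rogawski and Soudry \cite{gr,grs}. Proposition \ref{prop:wedge} is a variant of their work and of Clozel's results on cup products \cite{clozel}. We include a proof because we need it for anisotropic groups.
\end{rem}

\subsection{Extensions and limitations}

\subsubsection{Other unitary groups}
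Theorem \ref{thm:theta}, which says that the theta classes lie in CM motives, holds in every rank and signature. Rank three is used only to show that these classes and the Chern classes generate the cohomology outside the middle degree.

\subsubsection{Algebraic cycles}
We do not prove that the Hodge classes of Theorem \ref{thm:main} are algebraic. The correspondences that we construct from abelian varieties to $X$ are algebraic except for one factor, the inverse of the hard Lefschetz isomorphism on $X^\sharp$. In the middle degree, we obtain nothing about the tempered cohomology beyond Theorem \ref{thm:surface}.

\section{Motives and unitary Shimura varieties}

\subsection{Motives}\label{ss:motives}

Let $\cM$ be the category of Andr\'e motives over $\C$. We use the following results of \cite{andre}.
\begin{itemize}
\item The category $\cM$ is semisimple and Tannakian, with Betti cohomology as a fibre functor. Algebraic correspondences and K\"unneth projectors define morphisms in $\cM$.
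\item Motivated classes are absolute Hodge. On a variety defined over a number field, they are defined over a finite extension of that field.
\item Hodge classes on abelian varieties are motivated.
\end{itemize}
Thus the Hodge realization is fully faithful on CM motives. CM motives satisfy the Mumford--Tate conjecture, since CM abelian varieties do \cite{pohlmann}. In particular, parts (1) and (2) of Theorem \ref{thm:main} follow from its first assertion.

For a smooth projective variety $X$, let
\[
H^i(X)_{\cm}\subset H^i(X,\C)
\]
be the complexified realization of the largest CM submotive of $h^i(X)$. We call its elements \emph{CM classes}. They form a subalgebra that contains the algebraic classes, and they are preserved by all morphisms in $\cM$. If $f$ is finite and surjective, then $\alpha$ is a CM class if and only if $f^*\alpha$ is one. We may therefore pass freely to finite covers.

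\subsection{Unitary Shimura varieties}\label{ss:shimura}

Let $\A$ and $\A_f$ be the rings of ad\`eles and finite ad\`eles of $F$. For each real place $v$, choose an embedding $\tau_v:E\to\C$ above $v$. Let $V$ be a hermitian $E$-space of any dimension, and let $(p_v,q_v)$ be the signature of $V_v=V\otimes_{E,\tau_v}\C$. Let $\Sigma$ be the set of real places at which $V$ is indefinite. We always assume that $\Sigma$ is a nonempty proper subset of the real places, and that $V$ is positive definite outside $\Sigma$.

Put $G=\SU(V)$ and $D_V=\prod_{v\in\Sigma}D_v$, where $D_v$ is the space of negative $q_v$-planes in $V_v$. For a neat congruence subgroup $\Gamma\subset G(F)$, the quotient $X_\Gamma=\Gamma\backslash D_V$ is smooth and projective. We write
\[
n_v=p_vq_v,\qquad n=\sum_v n_v=\dim X_\Gamma,\qquad q=\sum_v q_v.
\]
Let $c_v$ be the invariant Chern form of the canonical bundle of $D_v$. Its class on $X_\Gamma$ is algebraic, and $c=\sum_v c_v$ is ample.

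If $\dim V=3$ and $|\Sigma|=1$, we call $X_\Gamma$ a \emph{Picard surface}.

\begin{thm}[\cite{mr}; see also \cite{liu}]\label{thm:mr}
The Albanese variety of a Picard surface $Y$ has complex multiplication. Equivalently, $h^1(Y)$ is a CM motive.
\end{thm}

\subsection{Types}\label{ss:types}

A differential form on $X_\Gamma$ has \emph{type} $t=(a_v,b_v)_{v\in\Sigma}$ if it has bidegree $(a_v,b_v)$ along $D_v$ for each $v$. The projections onto types are parallel, so they commute with the Laplacian. Hence
\[
H^*(X_\Gamma,\C)=\bigoplus_t H^t,
\]
and the class of any closed form of type $t$ lies in $H^t$. Under Poincar\'e duality, $H^t$ pairs only with $H^{t^*}$, where $t^*=(n_v-a_v,n_v-b_v)_v$.

For $\epsilon\in\{\pm\}^\Sigma$, let $t(\epsilon)$ be the type whose $v$-component is $(q_v,0)$ if $\epsilon_v=+$ and $(0,q_v)$ if $\epsilon_v=-$. Reversing the complex structure on the factors with $\epsilon_v=-$ gives another K\"ahler structure on $X_\Gamma$. We call its holomorphic forms \emph{$\epsilon$-holomorphic}. They are harmonic, and $H^{t(\epsilon)}$ is the space of $\epsilon$-holomorphic forms of type $t(\epsilon)$.

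A base point $o\in D_V$ gives orthogonal decompositions $V_v=V_v^+\oplus V_v^-$ into positive and negative parts. It also gives maximal compact subgroups $K_v\subset G_v$, and holomorphic and antiholomorphic tangent spaces $\fp_v^\pm$. Given a sign $\epsilon_v$, put
\begin{equation}\label{eq:AB}
(A_v,B_v)=
\begin{cases}
(V_v^+,(V_v^-)^*)&\text{if }\epsilon_v=+,\\
((V_v^+)^*,V_v^-)&\text{if }\epsilon_v=-.
\end{cases}
\end{equation}
Then $\fp_v^{\epsilon_v}=A_v\otimes B_v$, and $\det A_v\simeq\det B_v$ as characters of $K_v$.

\section{Restriction to products of Picard surfaces}\label{sec:restriction}

In this section we show that $H^{t(\epsilon)}$ consists of CM classes once $\dim V$ is large compared with $q$.

\begin{lem}\label{lem:span}
Let $A$ and $B$ be complex vector spaces with $\dim A\ge\dim B=r$. Let $a_1,\dots,a_r\in A$ be linearly independent, and let $b_1,\dots,b_r$ be a basis of $B$. Then the orbit of
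\[
(a_1\otimes b_1)\wedge\cdots\wedge(a_r\otimes b_r)
\]
under $\GL(A)\times\GL(B)$ spans $\wedge^r(A\otimes B)$.
\end{lem}

\begin{proof}
The orbit contains $\bigwedge_j(x_j\otimes y_j)$ for all linearly independent tuples $(x_j)$ and $(y_j)$. Such tuples are dense, so the span contains this vector for arbitrary tuples. Pure tensors span $A\otimes B$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:large}
Suppose that $\dim V\ge 3q$. Then $H^{t(\epsilon)}\subset H^q(X_\Gamma)_{\cm}$ for every $\epsilon\in\{\pm\}^\Sigma$.
\end{prop}

\begin{proof}
Choose places $v(1),\dots,v(q)\in\Sigma$ so that each $v$ occurs $q_v$ times. By weak approximation, we can pick $3q$ mutually orthogonal vectors with prescribed signs, one after another. This gives an orthogonal decomposition
\[
V=V_0\oplus V_1\oplus\cdots\oplus V_q .
\]
Here $V_0$ is totally positive (possibly zero), and for $j\ge1$ the space $V_j$ has signature $(2,1)$ at $v(j)$ and $(3,0)$ at the other real places. Taking sums of negative lines gives a holomorphic embedding $\iota:\prod_{j\ge1}D_{V_j}\to D_V$. We choose the base point $o$ in its image.

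For $g\in G(F)$, the map $g\circ\iota$ descends to a morphism
\[
\iota_g:Y_{g,1}\times\cdots\times Y_{g,q}\longrightarrow X_\Gamma,
\]
where $Y_{g,j}$ is the Picard surface of level $\SU(V_j)(F)\cap g^{-1}\Gamma g$. Pullback followed by a K\"unneth projector is a morphism of motives
\[
r_g:h^q(X_\Gamma)\longrightarrow h^1(Y_{g,1})\otimes\cdots\otimes h^1(Y_{g,q}).
\]
Put $N=\bigcap_g\ker r_g$. Finitely many $g$ suffice in this intersection, so $h^q(X_\Gamma)/N$ is a CM motive by Theorem \ref{thm:mr}.

Define types on the source of $\iota_g$ by grouping the factors according to $v(j)$. Both $\iota_g^*$ and the K\"unneth projector preserve types. Hence the complexified realization $N_\C$ is the direct sum of its intersections with the $H^t$. We claim that
\begin{equation}\label{eq:kernel}
N_\C\cap H^{t(\epsilon)}=0\quad\text{for all }\epsilon .
\end{equation}

Let $\alpha$ be an $\epsilon$-holomorphic form in this intersection. The component of $\iota_g^*\alpha$ of degree one along each factor is again $\epsilon$-holomorphic, and its class is $r_g(\alpha)=0$. So this component vanishes as a form. For each $j$, choose a nonzero vector $\xi_j\in\fp_{v(j)}^{\epsilon_{v(j)}}$ tangent to $D_{V_j}$. Then
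\[
(g^*\alpha)_o(\xi_1\wedge\cdots\wedge\xi_q)=0
\]
for all $g\in G(F)$. By real approximation, this holds for all $g\in\prod_{v\in\Sigma}G_v$. In particular, each $(g^*\alpha)_o$ vanishes on the orbit of $\xi_1\wedge\cdots\wedge\xi_q$ under $\prod_vK_v$.

For $v(j)=v$ we have $\xi_j=a_j\otimes b_j$, where the $a_j\in A_v$ are linearly independent and the $b_j$ form a basis of $B_v$. The complexification of $K_v$ and the group $\GL(A_v)\times\GL(B_v)$ have the same image in $\GL(A_v\otimes B_v)$. By Lemma \ref{lem:span}, the orbit spans $\bigotimes_v\wedge^{q_v}\fp_v^{\epsilon_v}$. Thus $\alpha=0$, which proves \eqref{eq:kernel}.

The annihilator of $N$ under Poincar\'e duality is a submotive of $h^{2n-q}(X_\Gamma)$ isomorphic to $(h^q(X_\Gamma)/N)^\vee(-n)$. It is therefore a CM motive. By \eqref{eq:kernel}, its complexified realization contains $H^{t(\epsilon)^*}$ for every $\epsilon$.

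Now let $\alpha\in H^{t(\epsilon)}$. For reasons of degree, $c_v^k\wedge\alpha=0$ when $k>n_v-q_v$. Hence $c^{n-q}\wedge\alpha$ is a multiple of
\[
\prod_v c_v^{n_v-q_v}\wedge\alpha\in H^{t(-\epsilon)^*},
\]
and so is a CM class. By hard Lefschetz, multiplication by $c^{n-q}$ is an isomorphism from $h^q(X_\Gamma)$ to $h^{2n-q}(X_\Gamma)(n-q)$ in $\cM$. Thus $\alpha$ is a CM class.
\end{proof}

\section{Theta forms}\label{sec:theta}

In this section we remove the hypothesis on $\dim V$ for forms given by theta series.

\subsection{Weil representations}

Fix a nontrivial character of $\A/F$, and let $\eta$ be the quadratic character of $\A^\times/F^\times$ attached to $E$. Let $W$ be a skew-hermitian $E$-space. A unitary Hecke character of $E$ that restricts to $\eta^{\dim W}$ on $\A^\times$ is called a \emph{splitting character}. It determines a Weil representation $\omega_W=\omega_{W,\infty}\otimes\omega_{W,f}$ of $\U(V)(\A)\times\SU(W)(\A)$, attached to the symplectic $F$-space $V\otimes_EW$ \cite{kudla}. The action of $\SU(V)(\A)$ does not depend on the splitting character.

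We realize $\omega_W$ on Schwartz functions on the ad\`elic points of a Lagrangian subspace. Let $\Theta$ be the functional given by summation over the rational points. It is invariant under $\U(V)(F)\times\SU(W)(F)$, and we put
\[
\theta_\varphi(g)=\Theta(\omega_W(g)\varphi),\qquad g\in\U(V)(\A).
\]
An orthogonal decomposition of $V$ or of $W$ factors both $\omega_W$ and $\Theta$ as tensor products.

\subsection{The Fock model}\label{ss:fock}

Suppose that $\dim W=1$. At each real place, $W_v$ determines a sign $\epsilon_v$, and we use the notation \eqref{eq:AB} for this sign. The Fock model of $\omega_{W,v}$ is a dense submodule which, as a representation of $K_v$, is
\[
\cF_v=\Sym(A_v\oplus B_v)\otimes\det B_v ;
\]
see \cite{kv} or \cite[Ch.~VIII]{bw}. Up to nonzero constants, $\fp_v^{\epsilon_v}=A_v\otimes B_v$ acts by multiplication, and $\fp_v^{-\epsilon_v}$ acts by differentiating once in $A_v$ and once in $B_v$. The constant polynomial $1$ corresponds to a Gaussian.

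There are $K_v$-equivariant maps
\begin{align*}
\varphi_v&:\wedge^{q_v}\fp_v^{\epsilon_v}\to\Sym^{q_v}A_v\otimes\det B_v\subset\cF_v,&
\textstyle\bigwedge_j(a_j\otimes b_j)&\mapsto\textstyle\prod_ja_j\otimes\bigwedge_jb_j,\\
\varphi'_v&:\wedge^{p_v}\fp_v^{\epsilon_v}\to\Sym^{p_v}B_v\otimes\det A_v\subset\cF_v,&
\textstyle\bigwedge_j(a_j\otimes b_j)&\mapsto\textstyle\prod_jb_j\otimes\bigwedge_ja_j .
\end{align*}
The second is used only for $v\in\Sigma$. For $v\notin\Sigma$ we have $\varphi_v=1$. The images of both maps are killed by $\fp_v^{-\epsilon_v}$.

Let $T\subset\Sigma$ and $\phi\in\omega_{W,f}$. Composing
\[
\bigotimes_{v\notin T}\varphi_v\otimes\bigotimes_{v\in T}\varphi'_v\otimes\phi
\]
with $\varphi\mapsto\theta_\varphi$ and restricting to $\prod_{v\mid\infty}G_v$, we obtain a differential form $\theta^T_{V,W}(\phi)$ on $X_\Gamma$, for $\Gamma$ small enough. It is $\epsilon$-holomorphic, and hence closed. Its degree along $D_v$ is $p_v$ for $v\in T$ and $q_v$ otherwise. We call it a \emph{theta form}.

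\subsection{Extension to a larger Shimura variety}

\begin{thm}\label{thm:theta}
The class of every theta form $\theta^T_{V,W}(\phi)$ is a CM class.
\end{thm}

\begin{proof}
We first reduce to the case $T=\emptyset$. Choose $a\in F^\times$ that is negative exactly at the places in $T$. Multiply the form on $V$ by $a$ and the form on $W$ by $a^{-1}$, and replace $\tau_v$ by its complex conjugate for $v\in T$. The group $G$, the symplectic space $V\otimes_EW$ and the Weil representation are unchanged. For $v\in T$, the new space $V_v$ is the dual of the old one, with positive part $(V_v^-)^*$ and negative part $(V_v^+)^*$. Passing to annihilators identifies the old and new domains $D_v$ holomorphically, so the variety $X_\Gamma$ is also unchanged. The spaces $A_v$ and $B_v$ are interchanged, and $\varphi'_v$ becomes $\varphi_v$.

Suppose then that $T=\emptyset$. Choose a totally positive hermitian space $V'$ such that $V^\sharp=V\oplus V'$ has dimension at least $3q$. The integers $q_v$ are the same for $V$ and $V^\sharp$, and there is a holomorphic inclusion $D_V\subset D_{V^\sharp}$. With the same base point, we have
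\[
A_v^\sharp=A_v\oplus A'_v,\qquad B_v^\sharp=B_v,\qquad \cF_v^\sharp=\cF_v\otimes\Sym A'_v .
\]
The restriction of $\varphi_v^\sharp$ to $\wedge^{q_v}(A_v\otimes B_v)$ is $\varphi_v\otimes1$. Hence, for any vector $\phi'$ in the finite Weil representation of $V'\otimes_EW$,
\begin{equation}\label{eq:extension}
\theta^\emptyset_{V^\sharp,W}(\phi\otimes\phi')\big|_{D_V}=\Theta(1\otimes\phi')\cdot\theta^\emptyset_{V,W}(\phi).
\end{equation}
Take $\phi'$ to be the characteristic function of a compact open subgroup. Then $\Theta(1\otimes\phi')$ is the sum of a Gaussian over a lattice. As the subgroup shrinks, this sum tends to the value of the Gaussian at $0$. So we may assume that $\Theta(1\otimes\phi')\ne0$.

The form $\theta^\emptyset_{V^\sharp,W}(\phi\otimes\phi')$ has type $t(\epsilon)$, so its class is a CM class by Proposition \ref{prop:large}. At sufficiently small levels, the inclusion $D_V\subset D_{V^\sharp}$ induces a morphism of projective varieties. The theorem now follows from \eqref{eq:extension}.
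\end{proof}

\section{Arthur packets and the proofs of Theorems \ref{thm:main} and \ref{thm:surface}}

\subsection{Classification}\label{ss:classification}

Let $G$ be as in the introduction, and let $\tilde G$ be the corresponding unitary group. If $G$ is of the first kind, anisotropy implies that $V$ is definite at some real place. We rescale $V$ so that its signatures are $(2,1)$ and $(3,0)$. Put
\[
S_K=\tilde G(F)\backslash\B^d\times\tilde G(\A_f)/K,\qquad H^*(S)=\varinjlim_KH^*(S_K,\C).
\]
For small $K$, the components of $S_K$ are quotients of $\B^d$ by congruence subgroups of $G(F)$, and one of them covers $X$. Let $\fg$ be the complexified Lie algebra of $\prod_{v\mid\infty}\tilde G_v$, and let $\tilde K=\prod_v\tilde K_v$ be the stabilizer of the base point.

The automorphic representations of $\tilde G(\A)$ occur with multiplicity one \cite[Ch.~14]{rog}. Matsushima's formula therefore reads
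\[
H^*(S)=\bigoplus_\pi H^*(\pi),\qquad H^*(\pi)=H^*(\fg,\tilde K;\pi_\infty)\otimes\pi_f .
\]
We consider only $\pi$ with $H^*(\pi)\ne0$. By \cite[Ch.~13--15]{rog} and \cite{rog92}, $\pi$ has a base change $\Pi$ to $\GL_3(\A_E)$, and exactly one of the following holds.
\begin{enumerate}
\item[(a)] The representation $\pi$ is a character.
\item[(b)] We have $\Pi=\mu|\cdot|^{1/2}\boxplus\mu|\cdot|^{-1/2}\boxplus\chi$, where $\mu$ and $\chi$ are unitary Hecke characters with $\mu|_{\A^\times}=\eta$ and $\chi|_{\A^\times}=1$. This case does not occur if $G$ is of the second kind.
\item[(c)] We have $\Pi=\boxplus_j\Pi_j$, where the $\Pi_j$ are distinct unitary cuspidal representations, and any character among them is trivial on $\A^\times$. In this case $\pi_v$ is in the discrete series at each noncompact real place, so $H^*(\pi)$ is concentrated in degree $2d$.
\end{enumerate}

Suppose that $d=1$, with noncompact place $v$. There are three cohomological discrete series representations $\mathcal D_e$, indexed by $e\in\{-1,0,1\}$. The Harish-Chandra parameter of $\mathcal D_e$ has entry $e$ on the factor $\U(1)$ of $\tilde K_v=\U(2)\times\U(1)$, and its cohomology has Hodge type $(1-e,1+e)$. The multiplicity formula \cite{rog,rog92} gives the following.
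\begin{enumerate}
\item[(M)] In cases (a) and (b), $m(\pi_f)\le1$. In case (c), there is an index $j$ such that $\mathcal D_e\otimes\pi_f$ is automorphic exactly when $(z/\bar z)^e$ occurs in the parameter of $\Pi_{j,v}$. Thus $\Pi_j$ is a representation of $\GL_{m(\pi_f)}(\A_E)$.
\end{enumerate}

We also need the criterion of Jiang and Wu for the occurrence of theta lifts \cite{jw,wu}. For $\dim V=3$ it has the following consequences, where $L^S$ denotes a partial standard $L$-function and $\pi$ is any irreducible automorphic representation of $\U(V)(\A)$.
\begin{enumerate}
\item[(T1)] Suppose that $L^S(s,\pi\times\mu^{-1})$ has a pole at $s=3/2$, where $\mu|_{\A^\times}=\eta$. Then for some $W$ of dimension one and some splitting character, $\pi$ is not orthogonal to the functions $\theta_\varphi$.
\item[(T2)] Suppose that $L^S(s,\pi)$ has a pole at $s=1$ and that $\pi$ is not a character. Then for some $W$ of dimension two and the trivial splitting character, $\pi$ is not orthogonal to the functions $\theta_\varphi$.
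\end{enumerate}

\subsection{The non-tempered cohomology}

\begin{thm}\label{thm:nontempered}
In cases (a) and (b), $H^*(\pi)$ consists of CM classes.
\end{thm}

\begin{proof}
In case (a), every class is a polynomial in the $c_v$ on each component.

In case (b), the function
\[
L^S(s,\pi\times\mu^{-1})=\zeta_E^S(s+\tfrac12)\,\zeta_E^S(s-\tfrac12)\,L^S(s,\chi\mu^{-1})
\]
has a pole at $s=3/2$. Let $W$ be given by (T1). By \cite{kv}, the Fock model is a direct sum $\cF_v=\bigoplus_k\cF_v^k$ of irreducible modules, where $k$ is the degree in $A_v$ minus the degree in $B_v$. The Fock model is dense. So for some $(k_v)$, the theta functions coming from
\[
\bigotimes_{v\mid\infty}\cF_v^{k_v}\otimes\omega_{W,f}
\]
are not all orthogonal to $\pi$. They form a submodule of the semisimple space of automorphic forms. By multiplicity one, this submodule contains $\pi$. Thus $\pi_v\simeq\cF_v^{k_v}$, and $H^*(\pi)$ lies in the image of
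\begin{equation}\label{eq:image}
\bigotimes_{v\mid\infty}H^*(\fg_v,\tilde K_v;\cF_v^{k_v})\otimes\omega_{W,f}\longrightarrow H^*(S).
\end{equation}

For $v\notin\Sigma$, the representation $\pi_v$ is trivial, so $k_v=0$. For $v\in\Sigma$, the lowest $K_v$-type of $\cF_v^k$ is $\Sym^kA_v\otimes B_v$ if $k\ge0$ and $B_v^{\otimes(1-k)}$ if $k\le0$. Up to sign and a central shift, its infinitesimal character is therefore
\[
(\tfrac12,-\tfrac12,k+\tfrac12).
\]
This must be a permutation of a shift of $(1,0,-1)$, so $k_v=1$ or $k_v=-2$. The cohomology of these two modules is given in \cite[VI.4]{bw}:
\begin{itemize}
\item The module $\cF_v^1$ has lowest $K_v$-type $\fp_v^{\epsilon_v}$. Its cohomology has basis $\varphi_v$ and $c_v\wedge\varphi_v$, in degrees one and three.
\item The module $\cF_v^{-2}$ is the discrete series representation with lowest $K_v$-type $\wedge^2\fp_v^{\epsilon_v}$. Its cohomology is spanned by $\varphi'_v$, in degree two.
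\end{itemize}

Put $T=\{v\in\Sigma\mid k_v=-2\}$. On each component, a class in the image of \eqref{eq:image} is then a linear combination of products of the $c_v$ with theta forms $\theta^T_{V,W}(\phi)$. It is a CM class by Theorem \ref{thm:theta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only cases (a) and (b) contribute in degrees $i\ne2d$. The theorem follows from Theorem \ref{thm:nontempered} and \S\ref{ss:motives}.
\end{proof}

\begin{rem}\label{rem:example}
Here is an example of the Hodge classes to which the theorem applies. Suppose that $E$ contains an imaginary quadratic field $k$, and that all the $\tau_v$ agree on $k$. Take $d=3$ and $T=\{v_0\}$, and choose $W$ with $\epsilon_v=-$ exactly at $v_0$. The theta forms are not all zero, and their type is $((0,2),(1,0),(1,0))$.

For this $W$, the theta one-forms on the auxiliary Picard surfaces have CM type induced from $k$; see \cite{liu}. So the Hodge structure generated by our forms embeds in a sum of copies of $H^1(A)^{\otimes4}$, where $A$ is an elliptic curve with CM by $k$. Its $(2,2)$-part is therefore spanned by Hodge classes. These are not combinations of products of divisors, since $H^2(X)$ is spanned by the $c_v$. The special cycles attached to proper subspaces of $V$ have codimension at least three.
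\end{rem}

\subsection{The tempered pieces of rank one}

Suppose now that $G$ is of the first kind and that $\Sigma=\{v\}$.

\begin{prop}\label{prop:wedge}
Suppose that $\pi$ is as in case (c), with $\pi_v=\mathcal D_{-1}$ and $m(\pi_f)=1$. Then $H^2(\pi)$ is contained in the span of the products of two holomorphic one-forms.
\end{prop}

\begin{proof}
By (M), one of the $\Pi_j$ is a character $\chi$ with $\chi_v(z)=(z/\bar z)^{-1}$. Write $\chi(z)=\xi(z/\bar z)$, where $\xi$ is an automorphic character of $\U(1)$, and put $\pi'=\pi\otimes(\xi\circ\det)^{-1}$. Then $L^S(s,\pi')$ is the product of $\zeta_E^S(s)$ and of $L$-functions of unitary cuspidal representations, which do not vanish at $s=1$ \cite{js76}. Let $W$ be given by (T2). The map
\[
P:\omega_W\longrightarrow L^2(\tilde G(F)\backslash\tilde G(\A))
\]
that sends $\varphi$ to the orthogonal projection of $\theta_\varphi$ on $\pi'$ is nonzero, continuous and $\SU(W)(F)$-invariant. It maps the Fock vectors onto $\pi'$.

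Fix an orthogonal decomposition $W=W_1\oplus W_2$, with signs $\epsilon_1$ and $\epsilon_2$ at $v$. The Fock model for $W$ is the tensor product of those for $W_1$ and $W_2$. For the trivial splitting character, $\tilde K_v$ acts by its natural action on polynomials, twisted by
\[
(\det V_v^+\otimes(V_v^-)^*)^{(\epsilon_1+\epsilon_2)/2};
\]
see \cite{paul}. The lowest $\tilde K_v$-type of $\pi'_v$ is
\[
\sigma=\wedge^2\fp_v^+\otimes\det V_v=(\det V_v^+)^2\otimes(V_v^-)^* ,
\]
and it must occur in the Fock model. There are three cases.
\begin{itemize}
\item If $\epsilon_1=\epsilon_2=-$, the centre of $\U(V_v^+)$ acts with negative weights, so $\sigma$ does not occur.
\item If $\epsilon_1\ne\epsilon_2$, the Fock model is a sum of $\U(V_v^+)$-modules $\Sym^aV_v^+\otimes\Sym^b(V_v^+)^*$. These contain no nontrivial character, so again $\sigma$ does not occur.
\item If $\epsilon_1=\epsilon_2=+$, then $\sigma$ occurs exactly once. It is spanned by the determinant $\delta\in\Sym(V_v^+\oplus V_v^+)$, which also spans the image of the wedge product of the two maps $\varphi_v$.
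\end{itemize}
So we are in the third case.

At a real place $w\ne v$, the group $\SU(V_w)=\SU(3)$ acts trivially on $\pi'_w$. If the signs of $W_1$ and $W_2$ at $w$ agree, the $\SU(3)$-invariant polynomials are the constants. If they differ, the invariants are the polynomials in the canonical element of $V_w\otimes V_w^*$. Multiplication by this element is the action of a root vector of $\mathfrak{su}(W_w)_\C$. In both cases the invariants are generated by $1$ under $\mathfrak{su}(W_w)_\C$.

Put $\varphi_\infty=\delta\otimes\bigotimes_{w\ne v}1$, and suppose that $P(\varphi_\infty\otimes\phi)=0$ for all $\phi\in\omega_{W,f}$. Then
\[
P(h\varphi_\infty\otimes\phi)=P(\varphi_\infty\otimes h^{-1}\phi)=0
\]
for $h\in\SU(W)(F)$. By real approximation, the left side vanishes for all $h\in\prod_{w\mid\infty}\SU(W_w)$. Differentiating, we find that $P$ kills every Fock vector that has type $\sigma$ at $v$ and is $\SU(3)$-invariant at the other real places. This contradicts surjectivity. Hence $P(\varphi_\infty\otimes\phi)\ne0$ for some $\phi$.

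The function $\xi(\det g)\,\theta_{\varphi_\infty\otimes\phi}(g)$ is a $\tilde K$-eigenvector with nonzero projection to the lowest $\tilde K$-type of $\pi$. It therefore defines a two-form on some $S_K$. On each component, this form is a linear combination of products
\[
\theta^\emptyset_{V,W_1}(\phi_1)\wedge\theta^\emptyset_{V,W_2}(\phi_2)
\]
of holomorphic one-forms. So the span of such products in $H^2(S)$ has nonzero projection to $H^2(\pi)$. The span of all products of holomorphic one-forms is stable under $\tilde G(\A_f)$, and $\pi_f$ occurs only once in $H^2(S)$. Hence this span contains $H^2(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The condition $m(\pi_f)=1$ is invariant under $\mathrm{Aut}(\C)$. So $h^2(S_K)_1$ is the image of a rational Hecke operator, and is indeed a motive. By Theorem \ref{thm:nontempered} and Proposition \ref{prop:wedge}, all its classes of type $(2,0)$ are CM classes. A complement to its largest CM submotive is thus of type $(1,1)$. By the Lefschetz $(1,1)$-theorem, this complement is a sum of copies of $\Q(-1)$, so it is zero.
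\end{proof}

\section{The Cartwright--Steger surface}

\subsection{Setup}

Let $E=\Q(\zeta_{12})$ and $F=\Q(\sqrt3)$. The field $E$ has class number one, and $E/F$ is unramified at all finite places. The primes $\fp_2$ and $\fp_3$ of $E$ above $2$ and $3$ have residue fields $\mathbb F_4$ and $\mathbb F_9$. Let $V$ be spanned by the unimodular hermitian $\cO_E$-lattice $\Lambda$ with Gram matrix
\[
\begin{pmatrix}\sqrt3+1&-1&0\\-1&\sqrt3-1&0\\0&0&-1\end{pmatrix}.
\]
It has signature $(2,1)$ at one real place and is definite at the other. Fix a subgroup $G_{21}$ of order $21$ in $\PU(\Lambda/\fp_3\Lambda)$. Let $K$ be the group of $k\in\U(\Lambda\otimes\hat\Z)$ such that $\det k\equiv1\bmod\fp_2$ and such that the image of $k$ modulo $\fp_3$ lies in $G_{21}$.

We use the following results of Cartwright, Koziarz and Yeung \cite{cky}.
\begin{itemize}
\item The surface $Z$ is the quotient of $\B$ by $\U(V)(F)\cap K$. (It is isomorphic to its complex conjugate \cite{by}.)
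\item We have $h^{1,0}=h^{2,0}=1$ and $h^{1,1}=3$. The Albanese variety is $\C/\Z[\zeta_3]$.
\item The Picard number is three. The totally geodesic curves denoted there by $E_1$, $E_3$ and $C$ have intersection matrix
\[
\begin{pmatrix}5&9&11\\9&9&9\\11&9&-1\end{pmatrix},
\]
of determinant $18^2$.
\end{itemize}

Write $H^2(Z,\Q)=\NS\oplus T$, where $\NS$ is the span of the divisor classes and $T$ is its orthogonal complement. Then $T$ has type $(2,0)+(0,2)$. The intersection form is unimodular of signature $(3,2)$, so $T$ is positive definite and its determinant is a square. Hence $\SO(T)$ is the norm one torus of $\Q(\sqrt{-1})$. This torus is the Hodge group of $T$, and the Hodge endomorphisms of $T$ form the field $\Q(\sqrt{-1})$.

\begin{lem}\label{lem:connected}
We have $S_K=Z$.
\end{lem}

\begin{proof}
By strong approximation, the set of components of $S_K$ is
\[
\U(1)(F)\backslash\U(1)(\A_f)/\det K .
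\]
Hilbert's Theorem 90 and the triviality of the class group give $\U(1)(\A_f)=\U(1)(F)\,\U(1)(\hat\cO_F)$. The group $K$ contains the scalars $\U(1)(\hat\cO_F)$ and the principal congruence subgroup of level $\fp_2\fp_3$. The norm one subgroup of $\mathbb F_9^\times$ has order four, so it consists of cubes. It follows that $\det K$ is the group of all $u\in\U(1)(\hat\cO_F)$ with $u\equiv1\bmod\fp_2$. The quotient of $\U(1)(\hat\cO_F)$ by this group is generated by $\zeta_3\in\U(1)(F)$.
\end{proof}

\subsection{Galois representations}

The proof of Lemma \ref{lem:connected} also shows that the centre $\U(1)(\A_f)$ acts trivially on $S_K$. So $Z$ is a Shimura variety for $\PU(V)$. It has a canonical model over $E$, over which the Hecke correspondences are defined. Let $\mathcal H_K$ be the Hecke algebra, fix an isomorphism $\Qbar_\ell\simeq\C$, and put
\[
r(\pi_f)=\Hom_{\mathcal H_K}\bigl(\pi_f^K,H^2(Z_{\Qbar},\Qbar_\ell)\bigr).
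\]
We use the computation of the zeta function of a Picard modular surface \cite{br92,rog92} in the following form. In case (c), the Frobenius eigenvalues of $r(\pi_f)$ at almost all primes are the Satake parameters of the representation $\Pi_j$ in (M), up to passing to the contragredient and twisting by a Hecke character.

\begin{lem}\label{lem:abelian}
The group $\Gal(\Qbar/E)$ acts on $T_\ell=T\otimes\Q_\ell(1)$ through $\SO(T_\ell)$.
\end{lem}

\begin{proof}
The action is orthogonal. The characteristic polynomials of Frobenius on $T_\ell$ are rational and independent of $\ell$, since this holds for $H^2$ and for $\NS$. So the determinant cuts out an extension $E'/E$ of degree at most two that is independent of $\ell$.

Let $\alpha^{\pm1}$ be the Frobenius eigenvalues at a good prime of $E'$. They have degree at most two over $\Q$. For almost all $\ell\equiv1\bmod4$ they lie in $\Q_\ell$, because $\SO(T_\ell)$ is then split. Hence $\alpha\in\Q(\sqrt{-1})$.

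Fix such an $\ell$, and write $T_\ell=\lambda\oplus\lambda^{-1}$ as a representation of $\Gal(\Qbar/E')$. The character $\lambda$ is Hodge--Tate with weights $\pm1$. It therefore has infinite order and comes from an algebraic Hecke character of $E'$ with values in $\Q(\sqrt{-1})$. If $x\mapsto\prod_\tau\tau(x)^{n_\tau}$ is its infinity type, then $n_\tau$ depends only on the restriction of $\tau$ to $\Q(\sqrt{-1})\subset E$. So this infinity type is invariant under $\Gal(E'/E)$.

If $E'\ne E$, the nontrivial element of $\Gal(E'/E)$ conjugates $\lambda$ to $\lambda^{-1}$. Then $\lambda^2$ has trivial infinity type, and hence finite order. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:cs-rank-one}
Let $\pi$ be the automorphic representation that contributes $H^{2,0}(Z)$. Then $m(\pi_f)=1$.
\end{prop}

\begin{proof}
Suppose that $m(\pi_f)\ge2$. By (M), we are in case (c). Both $\NS$ and $T$ are stable under the Hecke algebra and the Galois group, so $r(\pi_f)$ is the direct sum of their contributions. The contribution of $\NS$ has dimension at most one, since only $\mathcal D_0$ has Hodge type $(1,1)$. The contribution of $T$ is a sum of characters by Lemma \ref{lem:abelian}.

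Thus $r(\pi_f)$ is a sum of Hodge--Tate characters. The cuspidal representation $\Pi_j$ of $\GL_{m(\pi_f)}(\A_E)$ then has the same Satake parameters as an isobaric sum of Hecke characters. This contradicts the theorem of Jacquet and Shalika \cite{js81}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cs}}

By Proposition \ref{prop:cs-rank-one}, the motive with realization $T$ is contained in $h^2(S_K)_1$. So it is a CM motive by Theorem \ref{thm:surface}. The other summands of $h(Z)$ are Tate motives, $h^1(Z)$, and $h^3(Z)\simeq h^1(Z)(-1)$. These are CM motives as well.

A rational Hodge structure of rank two and type $(2,0)+(0,2)$ with multiplication by $\Q(\sqrt{-1})$ is unique up to isomorphism. Thus $T$ is isomorphic to the transcendental part of $H^2(A\times A,\Q)$. The Hodge realization is fully faithful on CM motives, so this is an isomorphism of motives. This proves (1).

The isomorphism is defined over $\Qbar$, so it respects algebraic de Rham cohomology over $\Qbar$. The periods of an algebraic holomorphic one-form on $A$ lie in $\Qbar\cdot\Gamma(1/4)^2/\sqrt\pi$. This proves (2).

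For (3), put $U=H^1(Z,\Q)$. By the K\"unneth formula, the cohomology of a power of $Z$ is a direct sum of Tate twists of spaces $U^{\otimes a}\otimes T^{\otimes b}$, each embedded by an algebraic correspondence. The Hodge groups of $U$ and $T$ are the norm one tori of $\Q(\sqrt{-3})$ and $\Q(\sqrt{-1})$. They are not isogenous, so the Hodge group of $U\oplus T$ is their product. Each of the two tori acts through a pair of mutually inverse characters. Up to permutation of the factors, the Hodge classes in $U^{\otimes a}\otimes T^{\otimes b}$ are therefore spanned by products of Hodge classes in $U\otimes U$ and in $T\otimes T$.

The Hodge classes in $U\otimes U$ are divisor classes on $Z\times Z$. Those in $T\otimes T$ correspond to Hodge endomorphisms of $T$. Since $m(\pi_f)=1$, the Hecke algebra acts on $T^{2,0}$ and $T^{0,2}$ by different characters. So the rational Hecke algebra maps onto the field $\Q(\sqrt{-1})$ of Hodge endomorphisms. The projector onto $T$ is algebraic, as it is for any surface, so these classes are algebraic too. This proves the Hodge conjecture for the powers of $Z$. The Tate conjecture follows, since their motives are CM motives and so satisfy the Mumford--Tate conjecture. \qed

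\end{document}
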